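\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\td{\operatorname{tr.deg}}
\def\Fil{\operatorname{Fil}}
\def\Der{\operatorname{Der}}

\begin{document}
\title{Lindemann--Weierstrass theorems for points of good reduction of Shimura varieties of Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf ABSTRACT.} We prove an inequality of Schanuel type over $\overline{\mathbb Q}_p$ for the crystalline periods of all smooth projective varieties over $\mathbb C_p$ of good reduction. As a first application we study varieties over finite extensions of $W(\overline{\mathbb F}_p)[\frac1p]$ whose $p$-adic Galois representations descend to finite extensions of $\mathbb Q_p$. We show that their spreads over $\overline{\mathbb Q}_p$ are of Shimura type. Thus such an abelian variety is a generic point of a weakly special subvariety, while such a Hodge generic curve of genus at least $4$ is defined over $\overline{\mathbb Q}_p$. As a second application we prove, in all dimensions, the analogue for Serre--Tate coordinates of the modular Lindemann--Weierstrass conjecture.

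\bigskip\noindent
{\bf KEY WORDS:} abelian scheme, algebraic independence, $F$-isocrystal, Galois representation, integral model, Serre--Tate coordinate, and Shimura variety

\bigskip\noindent
{\bf MSC 2020:} 11G18, 11J81, 11J85, 14D07, 14F30, 14G35

\section{Introduction}
We fix a prime $p$ and integers $g\ge 1$ and $N\ge 3$, with $N$ prime to $p$. We write $\mathcal A_{g,1,N}$ for the moduli scheme over $\mathbb Z_{(p)}$ of principally polarized abelian schemes of relative dimension $g$ with a level-$N$ structure. In [26], Vasiu studies integral models of Shimura varieties of Hodge type which are finite over $\mathcal A_{g,1,N}$. He describes their formal neighborhoods at smooth points through Barsotti--Tate groups. A point of such a model has therefore two kinds of coordinates: the algebraic ones, and the ones of its Barsotti--Tate group. We ask how these two are related over $\overline{\mathbb Q}_p$.

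\subsection{Basic problems}
The corresponding questions for the complex and the Tate uniformizations are classical. We recall two of them.

\medskip\noindent
{\bf (i)} {\it If the period point of a complex abelian variety is algebraic, is the transcendence degree of its field of moduli equal to the dimension of the smallest special subvariety that contains it?}

\smallskip\noindent
{\bf (ii)} {\it If $q_1,\ldots,q_n$ are multiplicatively independent algebraic numbers in the punctured unit disc, are the $3n$ values of the Eisenstein series $E_2$, $E_4$, and $E_6$ at them algebraically independent?}

\medskip
Question (i) is the modular Lindemann--Weierstrass conjecture; it is open for a product of two elliptic curves. Question (ii) has a positive answer for $n=1$ (see [23]; cf. also [5]) and it is open for $n\ge 2$. We answer the analogues of both questions for Serre--Tate coordinates. We also prove a version of (i) for all Newton polygons and for all smooth projective varieties.

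Our transcendence results are relative to $\overline{\mathbb Q}_p$. They do not answer (i) or (ii) themselves, and they give no information on the transcendence over $\mathbb Q$ of numbers that belong to $\overline{\mathbb Q}_p$. We also add nothing to the existence theory of integral models, for which see [26], [3], and [20].

\subsection{Notation}
Let $O$ be the ring of integers of $\mathbb C_p$ and let $k:=\overline{\mathbb Q}_p\subset\mathbb C_p$. Let $\breve{\mathbb Q}_p:=W(\overline{\mathbb F}_p)[\frac1p]\subset\mathbb C_p$ and let $\sigma$ be its Frobenius automorphism. The letter $K$ always denotes a finite extension of $\mathbb Q_p$ in $k$, and $O_K$ is its ring of integers. The absolute Galois group of $\breve K:=K\breve{\mathbb Q}_p$ is the inertia subgroup of $\text{Gal}(k/K)$. We fix a field isomorphism $\iota:k\to\mathbb C$, through which we apply Hodge theory to $k$-schemes.

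Let $t\in W(\overline{\mathbb F}_p)$ be such that $\sigma(t)=t+1$. Its $\sigma$-orbit is infinite and thus $t\notin k$. Let
$$\Pi:=k\big(t,\ \exp(z)\ \big|\ z\in (k+kt)\cap p^2O\big)\subset\mathbb C_p .$$
This field contains the periods of all unramified $p$-adic Galois representations, cf. Lemma \ref{L2}. Algebraic independence over $\Pi$ implies algebraic independence over $\mathbb Q_p$ and over $\mathbb Q$.

\subsection{Loci, monodromy groups, and periods}
Let $\mathcal S$ be a scheme of finite type over some $O_K$, let $\mathcal X\to\mathcal S$ be a smooth projective morphism, and let $m\in\mathbb N$. Let $x\in\mathcal S(O)$ and $X:=x^*(\mathcal X)$. By the {\it locus} of $x$ we mean its Zariski closure $Y$ in $\mathcal S_k$. The function field of $Y$ is a subfield $k(x)$ of $\mathbb C_p$; thus $\dim(Y)=\td_k k(x)$.

The degree $m$ cohomology of $\mathcal X$ defines a polarizable variation of $\mathbb Z$-Hodge structures on the smooth locus of $Y$. Let $H$ be the identity component of its algebraic monodromy group and let $\mathfrak h:=\text{Lie}(H)$. The group $H$ is a semisimple, normal subgroup of the generic Mumford--Tate group, cf. [1, Sect. 5]. So $\mathfrak h$ carries a Hodge structure of weight $0$. Let
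$$d_H:=\dim(\mathfrak h_{\mathbb C}/\Fil^0\mathfrak h_{\mathbb C}).$$
On the universal cover, the period map takes values in one $H(\mathbb R)^+$-orbit, and this orbit has complex dimension $d_H$.

The special fibre of $X$ descends to a scheme $X_0$ over a finite field $\mathbb F_{p^f}$. Let $D:=H^m_{\text{crys}}(X_0/W(\mathbb F_{p^f}))[\frac1p]$. We have the Berthelot--Ogus isomorphism
$$D\otimes\mathbb C_p\longrightarrow H^m_{\text{dR}}(X_{\mathbb C_p}/\mathbb C_p),\leqno (1)$$
cf. [8, Thm. 2.4] and Subsection 3.1. Its source has a natural $k$-structure $D_k$ and its target has a natural $k(x)$-structure. Let $\Omega$ be the matrix of (1) with respect to bases of these two structures. The field $k(x,\Omega)$ does not depend on the bases.

\begin{theorem}[Basic Theorem]\label{T1}
Let $n\in\mathbb N$ and let $z=(z_1,\ldots,z_n)\in (p^2O)^n$. We write $e^z:=(\exp(z_1),\ldots,\exp(z_n))$. Then the following two properties hold:

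\medskip
{\bf (a)} If the $z_i$'s are $\mathbb Q$-linearly independent modulo $k$ and $\dim(H)+n>0$, then $\td_k k(x,\Omega,z,e^z)\ge\dim(H)+n+1$.

\smallskip
{\bf (b)} If the $z_i$'s are $\mathbb Q$-linearly independent modulo $k+kt$, then we have $\td_\Pi\Pi(x,\Omega,z,e^z)\ge\dim(H)+n$.
\end{theorem}

\begin{definition}
We say that the Galois representation of $x$ {\rm descends} if for some $K$ we have $x\in\mathcal S(O_{\breve K})$ and the action of the inertia group of $K$ on $H^m_{\text{\rm \'et}}(X_{\mathbb C_p},\mathbb Q_p)$ extends to a continuous action of $\text{\rm Gal}(k/K)$.
\end{definition}

This condition holds if $x$ is defined over $k$. The next theorem describes all other ways in which it can hold.

\begin{theorem}[Main Theorem]\label{T2}
We assume that the Galois representation of $x$ descends. Then the following two properties hold:

\medskip
{\bf (a)} The Hodge types of $\mathfrak h$ belong to $\{(-1,1),(0,0),(1,-1)\}$. Thus the $H(\mathbb R)^+$-orbit mentioned above is a hermitian symmetric domain.

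\smallskip
{\bf (b)} The period map of $Y$ has generic rank $d_H$, and $\td_\Pi\Pi(x)\ge d_H$.
\end{theorem}

\begin{corollary}\label{C1}
Let $X$ be a smooth projective scheme over $O_{\breve K}$ of relative dimension $m$ which is of one of the following two kinds:

\medskip\noindent
{\bf (i)} a curve of genus at least $4$;

\smallskip\noindent
{\bf (ii)} a hypersurface of $\mathbb P^{m+1}$ of degree at least $m+3$, with $m\ge 2$.

\medskip\noindent
We assume that, for some embedding $\mathbb C_p\hookrightarrow\mathbb C$, the Mumford--Tate group of the primitive middle cohomology of $X$ contains the full symplectic or special orthogonal group. Then $X_{\mathbb C_p}$ is definable over $\overline{\mathbb Q}_p$ if and only if its Galois representation in degree $m$ descends.
\end{corollary}

\subsection{Shimura varieties}
In this subsection $\mathcal S$ is the extension to some $O_K$ of one of the integral models $\mathcal N/H^{(p)}$ of [26, Subsects. 1.4 and 2.2] of a Shimura variety of Hodge type. We take $\iota$ to be compatible with the two embeddings of the reflex field. We take $m=1$, and $\mathcal X$ is the pullback of the universal abelian scheme via the finite morphism $\mathcal S\to\mathcal A_{g,1,N,O_K}$. Neither the prime $p$ nor the level at $p$ is restricted. In this situation $d_H$ is the dimension of the smallest weakly special subvariety of $\mathcal S_k$ that contains $Y$, cf. [22, Part I, Sects. 3 and 4].

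\begin{corollary}\label{C2}
We assume that $x\in\mathcal S(O_{\breve K})$ and that the Barsotti--Tate group of $X$ is isogenous over $O_{\breve K}$ to one defined over $O_K$. Then $Y$ is weakly special. In particular, if the adjoint group of the Shimura variety is $\mathbb Q$--simple and $x$ is Hodge generic, then $\td_k k(x)$ is either $0$ or $\dim(\mathcal S_k)$.
\end{corollary}

If $X_0$ is ordinary, then a basis of the Tate module $T_p(X_0(\overline{\mathbb F}_p))$ defines {\it Serre--Tate coordinates} $q_{ij}=q_{ji}\in O^\times$ of $x$, with $1\le i,j\le g$ (see [18, Thm. 2.1]).

\begin{theorem}\label{T3}
Let $x\in\mathcal S(O)$ be such that $X_0$ is ordinary. Then the following three properties hold:

\medskip
{\bf (a)} We have $\td_\Pi\Pi(x,(q_{ij}))\ge d_H$.

\smallskip
{\bf (b)} If all $q_{ij}$'s belong to $k$, then $Y$ is the smallest special subvariety that contains $x$. The transcendence degrees of $x$ over $\mathbb Q$, over $\mathbb Q_p$, and over $\Pi$ are all equal to the dimension of this special subvariety.

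\smallskip
{\bf (c)} If $x$ is defined over $k$, then each multiplicatively independent family of $q_{ij}$'s is algebraically independent over $\Pi$. In particular, each $q_{ij}$ is either a root of unity or transcendental over $\mathbb Q_p$.
\end{theorem}

Let $E$ be an elliptic curve over $O$ with ordinary reduction. We fix an isomorphism $\hat E\simeq\hat{\mathbb G}_m$ and we let $\omega$ be the pullback of $dT/(1+T)$. We write $(E_{\mathbb C_p},\omega)$ as $(v^2=4u^3-g_2u-g_3,\,du/v)$. Let $s\in\mathbb C_p$ be such that $u\,du/v+s\,\omega$ spans the slope $0$ line of (1). Up to non-zero rational factors, $s$, $g_2$, and $g_3$ are the values at $E$ of the $p$-adic Eisenstein series $E_2$, $E_4$, and $E_6$, cf. [17, Apps. 1 and 2].

\begin{corollary}\label{C3}
We consider $n$ pairwise non-isogenous elliptic curves over $O$ with ordinary reduction. We assume that their Serre--Tate coordinates belong to $k$ and are not roots of unity. Then the $3n$ values of $E_2$, $E_4$, and $E_6$ at them are algebraically independent over $\Pi$. In particular, so are their $n$ $j$-invariants.
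\end{corollary}

\begin{remark}
Both alternatives of Corollary \ref{C2} occur. By the Baire category theorem, there exist Hodge generic points of $\mathcal A_{g,1,N}$ whose Serre--Tate coordinates belong to $1+p^2\mathbb Z_p$. Their Barsotti--Tate groups descend to Kummer extensions over $\mathbb Z_p$. Their transcendence degree over $\mathbb Q_p$ is $g(g+1)/2$, cf. Theorem \ref{T3} (b).
\end{remark}

\subsection{On contents and proofs}
Section 2 contains two lemmas on $\mathbb C_p$. The first one turns finitely many elements of $\mathbb C_p$ into convergent power series over $k$, without creating or destroying algebraic relations. The second one shows that an isomorphism over $\breve{\mathbb Q}_p$ between $F$-isocrystals over finite fields has coefficients in $\Pi$.

In Section 3 we combine the first lemma with an Ax--Schanuel theorem. We obtain enough derivations to move the period matrix in every direction of $\mathfrak h$, while fixing any given finite subset of $\Pi$ (see Key Theorem \ref{T4}). The Basic Theorem follows.

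In Section 4 we prove the Main Theorem and Corollaries \ref{C1} and \ref{C2}. The point is that, if the Galois representation descends, then the Hodge filtration of $D\otimes\mathbb C_p$ is defined over $\Pi$. Griffiths transversality then applies to all of $\mathfrak h$. Section 5 treats ordinary points. Appendix A proves the form of the Ax--Schanuel theorem that we use.

\subsection{On literature}
The functional transcendence input is not ours. It goes back to Ax [2]; see [21] for Shimura varieties and [4] for variations of Hodge structures. Appendix A follows the differential method of Ax and of Bl\'azquez-Sanz, Casale, Freitag, and Nagloo [9].

The idea of deducing statements on numbers from Ax's theorem by means of suitable derivations is used in [19] and [6] for the exponential function, and in [12] for the $j$-function. Theorem \ref{T1} (a) is a $p$-adic instance of this idea, in which the field of constants is exactly $\overline{\mathbb Q}_p$. To the best of our knowledge, the passage to the field $\Pi$, Theorems \ref{T2} and \ref{T3}, and Corollaries \ref{C1} to \ref{C3} are new. An exception is the last sentence of Theorem \ref{T3} (c), which can also be read directly from the Galois action on Serre--Tate coordinates.

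The linearity of special subvarieties in Serre--Tate coordinates is due to Noot [24] and Moonen [22]. Criteria of Schneider type and theorems of Ax--Lindemann type for $p$-adic period maps are proved by Howe [15] and by Howe and Klevdal [16]. These compare two period maps of a local Shimura variety, whereas we compare a period map with the algebraic coordinates of a global moduli space.

\section{Preliminaries}
We write $K\langle S\rangle=K\langle S_1,\ldots,S_e\rangle$ for the Tate algebra in $e$ variables and $O_K\langle S\rangle$ for its subring of series with integral coefficients.

\begin{lemma}\label{L1}
Let $a_1,\ldots,a_l\in O$. Then there exist $e\in\mathbb N$, an arbitrarily large $K$, and an injective continuous $K$-algebra homomorphism $\epsilon:K\langle S_1,\ldots,S_e\rangle\to\mathbb C_p$ such that each $a_i$ belongs to $\epsilon(O_K+pO_K\langle S\rangle)$.
\end{lemma}

\begin{proof}
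By a chart we mean a continuous $K$-algebra homomorphism $\epsilon:K\langle S_1,\ldots,S_e\rangle\to\mathbb C_p$, for some $K$ and $e$, whose image contains all $a_i$'s. Charts exist with $e=l$. We check that each chart for which $e$ is minimal is injective.

If not, then $B:=K\langle S\rangle/\text{Ker}(\epsilon)$ is an affinoid domain of dimension $e'<e$. Let $K\langle U_1,\ldots,U_{e'}\rangle\subset B$ be a Noether normalization. It is generically \'etale. As $\epsilon$ is injective on $B$, it is \'etale at the $\mathbb C_p$-valued point $\epsilon$ of $\text{Sp}(B)$.

By the implicit function theorem, over a closed polydisc of some radius $|p|^c$ around $\epsilon(U)$ there exists a section $\rho$ of $\text{Sp}(B)_{\mathbb C_p}$ which passes through $\epsilon$ and has values in the \'etale locus. As $k$ is dense in $\mathbb C_p$, this polydisc has a center $u_0\in k^{e'}$. The point $\rho(u_0)$ lies in the finite fibre over $u_0$, and so it is defined over a finite extension $K'$ of $K$. By \'etaleness, the Taylor series of $\rho$ at $u_0$ has coefficients in $K'$. Thus $\epsilon$ factors through $K'\langle (U-u_0)/p^c\rangle$. This contradicts the minimality of $e$.

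We can enlarge $K$, and we can replace the unit polydisc by a smaller closed polydisc that contains $\epsilon(S)$ and has a center in $k^e$. The new chart is still minimal and therefore injective. If the new polydisc is small enough, then the series that represent the $a_i$'s are integral and constant modulo $p$.
\end{proof}

\begin{lemma}\label{L2}
{\bf (a)} Let $M\subset\breve{\mathbb Q}_p$ be a finite dimensional $\mathbb Q_p$-subspace which is stable under $\sigma^f$ for some $f\ge 1$. Then $M\subset\Pi$.

\smallskip
{\bf (b)} Let $D$ and $D'$ be $F$-isocrystals over finite fields. Then each isomorphism $D'\otimes\breve{\mathbb Q}_p\to D\otimes\breve{\mathbb Q}_p$ of $F$-isocrystals is defined over $\Pi$.
\end{lemma}

\begin{proof}
The automorphism $\sigma^f$ preserves the lattice $M\cap W(\overline{\mathbb F}_p)$. Let $b$ be a row vector formed by a basis of this lattice. By replacing $f$ with a multiple, we can assume that $\sigma^f(b)=b\exp(\nu)$, where $\nu$ is a matrix with entries in $p^2\mathbb Z_p$.

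Let $t'\in W(\overline{\mathbb F}_p)$ be such that $\sigma^f(t')=t'+1$. As $ft'-t$ is fixed by $\sigma^f$, we have $t'\in k+kt$. The row vector $b\exp(-t'\nu)$ is fixed by $\sigma^f$ and thus has entries in $k$. The Jordan decomposition of $\nu$ shows that the entries of $\exp(t'\nu)$ are polynomials over $k$ in $t'$ and in the numbers $\exp(\lambda t')$, where $\lambda\in k\cap p^2O$ runs through the eigenvalues of $\nu$. So part (a) holds.

For part (b), we can assume that $D$ and $D'$ are over the same field $\mathbb F_{p^f}$. Let $\Phi$ and $\Phi'$ be the matrices of the $f$-th powers of their Frobenius maps. The matrix $\beta$ of the isomorphism satisfies $\Phi\,\sigma^f(\beta)=\beta\,\Phi'$. Thus the $W(\mathbb F_{p^f})[\frac1p]$-span of the entries of $\beta$ is stable under $\sigma^f$, and part (a) applies to it.
\end{proof}

\section{Crystalline applications}
\subsection{Basic setting}
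We use the notation of Subsection 1.3. Let $z_1,\ldots,z_n\in p^2O$ and let $y_i:=\exp(z_i)$. We can assume that $\mathcal S$ is affine. We apply Lemma \ref{L1} to the coordinates of $x$, to $t$, and to the numbers $z_i/p^2$. Through $\epsilon$ we view $R:=O_K\langle S\rangle$ as a subring of $O$. It contains each $y_i$.

Let $F$ be the algebraic closure in $\mathbb C_p$ of the field of fractions of $R$. The derivations $\partial_j:=\partial/\partial S_j$ extend uniquely to $F$. Their field of constants in the field of fractions of $R$ is $K$. Therefore:

\medskip\noindent
{\bf (i)} {\it The common kernel in $F$ of $\partial_1,\ldots,\partial_e$ is $k$. Moreover, $\partial_jy_i=y_i\partial_jz_i$.}

\medskip
As $\epsilon$ is injective, $x$ comes from a point of $\mathcal S(R)$. Let $\mathcal X_R$ be the corresponding pullback of $\mathcal X$ and let $X'$ be its fibre over $O_K$ at $S=0$. The coordinates of $x$ are constant modulo $p$, and so $\mathcal X_R$ and $X'_R$ have the same reduction modulo $p$. The crystalline cohomology of this reduction relative to $R$ gives an isomorphism
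$$H^m_{\text{dR}}(X'_K/K)\otimes_KR[\tfrac1p]\longrightarrow H^m_{\text{dR}}(\mathcal X_R/R)[\tfrac1p]\leqno (2)$$
which is horizontal for the Gauss--Manin connections, cf. [7, Sect. 7]. By [8, Thm. 2.4] we have $D\otimes K=H^m_{\text{dR}}(X'_K/K)$. The isomorphism of loc. cit. is built from the reduction modulo $p$; thus (1) is the extension of (2) via $\epsilon$.

Let $\Gamma$ be the matrix of the Gauss--Manin connection $\nabla$ in the chosen basis over $k(x)$. From (2) we get:

\medskip\noindent
{\bf (ii)} {\it The entries of $\Omega$ belong to $F$, and the matrix of differential forms $\vartheta:=\Omega^{-1}(d\Omega+\Gamma\Omega)$ of $F$ over $k$ vanishes on each $\partial_j$.}

\subsection{The torsor of horizontal frames}
Let $Y'$ be a connected, finite \'etale cover of a smooth, dense open subscheme of $Y$ whose algebraic monodromy group is $H$. We lift $x$ to a point of $Y'(F)$.

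Let $P$ be the Zariski closure of a horizontal leaf in the frame bundle of $H^m_{\text{dR}}(\mathcal X_{Y'}/Y')$. As $\nabla$ has regular singularities, $P$ is an $H_k$-torsor over $Y'$ to which $\nabla$ restricts, cf. [10]. All its leaves are Zariski dense in it.

The frame bundle is $P\times^{H_k}\text{GL}_r$, where $r$ is the dimension of $D$. Its natural morphism to $H_k\backslash\text{GL}_r$ is constant along the leaves. By properties (i) and (ii), the image of $\Omega$ under this morphism is a $k$-valued point. Thus, after a change of the basis of $D_k$, we can assume that
$$\Omega\in P(F).$$
In this way $H_k$ becomes a subgroup of $\text{GL}(D_k)$ and $\vartheta$ takes values in $\mathfrak h\otimes F$.

\begin{theorem}[Key Theorem]\label{T4}
Let $\Pi_0\subset\Pi$ be a finitely generated extension of $k$. Let $z_1,\ldots,z_n\in p^2O$ be $\mathbb Q$-linearly independent modulo $k+kt$. Then $F$ can be chosen to contain $\Pi_0$ and to have the following property. For all $\xi\in\mathfrak h\otimes F$ and $w\in F^n$ there exists a derivation $\delta$ of $F$ such that
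$$\delta(\Pi_0)=0,\qquad\vartheta(\delta)=\xi,\qquad\delta z_i-y_i^{-1}\delta y_i=w_i\quad(1\le i\le n).$$
\end{theorem}

\begin{proof}
There exist $z'_1,\ldots,z'_l\in(k+kt)\cap p^2O$ which are $\mathbb Q$-linearly independent modulo $k$ and such that each element of $\Pi_0$ is algebraic over $k(t,y'_1,\ldots,y'_l)$, where $y'_i:=\exp(z'_i)$. The $n+l$ numbers $z_i$ and $z'_i$ are $\mathbb Q$-linearly independent modulo $k$. We perform the construction of Subsection 3.1 for all of them.

By Proposition \ref{PA} of Appendix A, there exists a $k$-derivation $\delta$ of $F$ which satisfies the last two required identities as well as the identities $\delta y'_i=y'_i\delta z'_i$. As $t\notin k$, some $F$-linear combination $\partial$ of the $\partial_j$'s satisfies $\partial t=1$. We replace $\delta$ by $\delta-\delta(t)\partial$. This preserves all the identities, cf. properties (i) and (ii), and now we have $\delta t=0$. Hence $\delta z'_i=0$ and therefore $\delta y'_i=0$. Thus $\delta(\Pi_0)=0$.
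\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Let $F_1:=k(x,\Omega,z,e^z)\subset F$. The rule
$$\delta\mapsto\big(\vartheta(\delta),(\delta z_i-y_i^{-1}\delta y_i)_i\big)$$
defines an $F$-linear map $\Der_k(F_1,F)\to(\mathfrak h\otimes F)\oplus F^n$. Its source has dimension $\td_kF_1$.

Under the hypotheses of part (a), this map is onto by Proposition \ref{PA}. In particular $F_1\neq k$. So some $\partial_j$ is non-zero on $F_1$, and it belongs to the kernel. This proves part (a).

Under the hypothesis of part (b), Theorem \ref{T4} gives $\td_{\Pi_0}(\Pi_0F_1)\ge\dim(H)+n$ for each finitely generated $\Pi_0\subset\Pi$. This proves part (b).\hfill$\square$

\section{Proof of the Main Theorem \ref{T2}}
Let $\tau=(\tau^i)_{i\in\mathbb Z}$ be the filtration of $D\otimes\mathbb C_p$ which corresponds via (1) to the Hodge filtration $(\Fil^i)_{i\in\mathbb Z}$. Thus $\Fil^i=\Omega\tau^i$.

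\begin{proposition}\label{P1}
If $\tau$ is defined over $\Pi$, then the conclusions (a) and (b) of Theorem \ref{T2} hold.
\end{proposition}

\begin{proof}
Let $\Pi_0\subset\Pi$ be an arbitrary finitely generated extension of $k$ over which $\tau$ is defined. We apply Theorem \ref{T4} with $n=0$. Let $\xi\in\mathfrak h\otimes F$ and let $\delta$ be a $\Pi_0$-derivation of $F$ such that $\vartheta(\delta)=\xi$. For each $\Pi_0$-rational vector $v\in\tau^i$ we have $\delta v=0$, and therefore
$$\nabla_\delta(\Omega v)=\Omega\,\xi v.\leqno (3)$$

By Griffiths transversality, the left hand side of (3) belongs to $\Fil^{i-1}$. So $\xi\tau^i\subset\tau^{i-1}$ for all $i$ and all $\xi$. But $\Omega(\mathfrak h\otimes F)\Omega^{-1}$ is the fibre at the generic point of $Y'$ of the de Rham realization of the variation of Hodge structures $\mathfrak h$. We get that $\mathfrak h_{\mathbb C}=\Fil^{-1}\mathfrak h_{\mathbb C}$. By Hodge symmetry, the conclusion (a) holds.

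Modulo $\Fil^i$, Formula (3) says that the Kodaira--Spencer map takes the restriction of $\delta$ to $k(x)$ to the class of $\xi$ in $\mathfrak h_F/\Fil^0\mathfrak h_F$. As $\xi$ is arbitrary, the period map has generic rank at least $d_H$, and hence equal to $d_H$. For the same reason, the $\Pi_0$-derivations from $\Pi_0(x)$ to $F$ form a vector space of dimension at least $d_H$. Thus $\td_{\Pi_0}\Pi_0(x)\ge d_H$ for all such $\Pi_0$, and the conclusion (b) holds.
\end{proof}

\subsection{End of the proof of Theorem \ref{T2}}
Let $V$ be a representation of $\text{Gal}(k/K)$ that extends $H^m_{\text{\'et}}(X_{\mathbb C_p},\mathbb Q_p)$. By the crystalline comparison theorem (see [25]), the restriction of $V$ to the inertia group is crystalline, and its filtered $F$-isocrystal is $(D\otimes\breve{\mathbb Q}_p,\tau)$.

The functor $D_{\text{crys}}$ commutes with the passage from $K$ to $\breve K$, cf. [13, Sect. 5.1]. Thus $V$ is crystalline. If $(D',\tau')$ is its filtered $F$-isocrystal, then we have an isomorphism $\beta:D'\otimes\breve{\mathbb Q}_p\to D\otimes\breve{\mathbb Q}_p$ of $F$-isocrystals that takes $\tau'$ to $\tau$.

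The filtration $\tau'$ is defined over $K$, and $\beta$ is defined over $\Pi$ by Lemma \ref{L2} (b). So $\tau$ is defined over $\Pi$ and Proposition \ref{P1} applies.\hfill$\square$

\subsection{Proof of Corollary \ref{C1}}
If $X_{\mathbb C_p}$ is isomorphic to the extension of a variety over $k$, then such an isomorphism exists already over a finite extension of $\breve K$. So the Galois representation descends.

For the converse, we take $\mathcal S$ to be the Hilbert scheme of smooth tricanonical curves or of smooth hypersurfaces. Let $j:\mathbb C_p\hookrightarrow\mathbb C$ be the embedding of the statement. The locus $Y$ is defined over a countable subfield of $k$, and we choose $\iota$ to agree with $j$ on this subfield. Then $j(x)$ is a smooth complex point of $Y$. Hence the generic Mumford--Tate group over $Y$ contains the full symplectic or special orthogonal group, which in our cases is almost simple. Thus $H$ is either this group or trivial.

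We exclude the first possibility. For curves of genus $g\ge 4$, it would give $d_H=g(g+1)/2>3g-3$, which contradicts Theorem \ref{T2} (b). For hypersurfaces we have $h^{m,0}\ge 2$, so it would give $\mathfrak h^{-m,m}\neq 0$. As $m\ge 2$, this contradicts Theorem \ref{T2} (a).

So $H$ is trivial and the period map of $Y$ is constant. We apply the Torelli theorem for curves, or the infinitesimal Torelli theorem for hypersurfaces (see [14]). We get that $Y$ is contained in one orbit of the projective linear group. Therefore $X_{\mathbb C_p}$ is isomorphic to the extension of the fibre of $\mathcal X$ at a $k$-valued point of $Y$.\hfill$\square$

\subsection{Proof of Corollary \ref{C2}}
The hypothesis implies that the Galois representation of $x$ descends. By Theorem \ref{T2} (b) we have $\dim(Y)\ge d_H$. But $Y$ is contained in a weakly special subvariety of dimension $d_H$, and so it is equal to it. If the adjoint group is $\mathbb Q$--simple, then a weakly special subvariety through a Hodge generic point is either a point or a connected component.\hfill$\square$

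\section{Applications to ordinary points}
We are in the situation of Subsection 1.4 and $X_0$ is ordinary. Theorem \ref{T3} is not affected by the finite morphism $\mathcal S\to\mathcal A_{g,1,N,O_K}$, so we assume that $\mathcal S=\mathcal A_{g,1,N,O_K}$.

\subsection{Logarithms of Serre--Tate coordinates}
Let $\varphi$ be the Frobenius map of $D$ and let $D=D^0\oplus D^1$ be the slope decomposition. The subspace $\tau^1$ is the graph of a linear map
$$\ell(x)\in\text{Hom}(D^1,D^0)\otimes\mathbb C_p.$$
There exist bases $(a_i)$ of $D^0\otimes\breve{\mathbb Q}_p$ and $(b_i)$ of $D^1\otimes\breve{\mathbb Q}_p$ such that for all lifts $x$ of the given ordinary point we have
$$\varphi(a_i)=a_i,\qquad\varphi(b_i)=pb_i,\qquad\ell(x)(b_i)=\sum_j\log(q_{ij})\,a_j ,\leqno (4)$$
cf. [11, Sect. 1.4] and [18, Sect. 4]. These bases are defined over $\Pi$ by Lemma \ref{L2} (b). Therefore:

\medskip\noindent
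{\bf (i)} {\it The field of definition of $\tau$ over $\Pi$ is $\Pi((\log q_{ij}))$.}

\medskip
Let $K$ be large enough and let $\mathbb F_{p^f}$ be its residue field; we take $X_0$ and $D$ over $\mathbb F_{p^f}$. Let $\sigma_K$ be the Frobenius automorphism of $\breve K$ over $K$. Let $\pi$ be the linear automorphism $\varphi^f$ of $D$. It is semisimple. Let $\alpha_1,\ldots,\alpha_g$ be its eigenvalues on $D^0$; its eigenvalues on $D^1$ are the numbers $p^f/\alpha_i$. From (4) we get
$$(1\otimes\sigma_K)(a_i)=\pi^{-1}a_i,\qquad(1\otimes\sigma_K)(b_i)=p^f\pi^{-1}b_i.\leqno (5)$$
Let $\gamma$ be the linear automorphism $\ell\mapsto p^{-f}\pi^{-1}\ell\,\pi$ of $\text{Hom}(D^1,D^0)$. It is semisimple, with eigenvalues $(\alpha_i\alpha_j)^{-1}$. All these are algebraic numbers of complex absolute value $p^{-f}$. Thus none is a root of unity, and each multiplicative relation among them has total degree $0$. Hence:

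\medskip\noindent
{\bf (ii)} {\it The Zariski closure of the group generated by $\gamma$ contains the homotheties.}

\subsection{Proof of Theorem \ref{T3} (a)}
We consider the $\mathbb Q$-span of the $\log q_{ij}$'s in $\mathbb C_p/(k+kt)$. It has a basis $z_1,\ldots,z_n\in p^2O$ formed by numbers of the form $p^c\log q_{ij}$. For $c$ large, each $\exp(z_i)$ is a power of some $q_{ij}$.

By property (i), $\tau$ is defined over $\Pi(z)$. The matrix $\Omega$ is a point of the variety of those frames in the fibre $P_x$ which take $\tau$ to the Hodge filtration. This variety is defined over an algebraic extension of $\Pi(x,z)$. It is a torsor under the stabilizer of $\tau$ in $H$, and so it has dimension $\dim(H)-d_H$. From Theorem \ref{T1} (b) we get
$$\dim(H)+n\le\td_\Pi\Pi(x,e^z)+n+\dim(H)-d_H.$$
Thus $\td_\Pi\Pi(x,(q_{ij}))\ge\td_\Pi\Pi(x,e^z)\ge d_H$.\hfill$\square$

\subsection{Proof of Theorem \ref{T3} (b)}
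Part (a) gives $d_H\le\td_\Pi\Pi(x)\le\dim(Y)\le d_H$. So $Y$ is weakly special. A weakly special subvariety that contains a special point is special, cf. [22, Part I, Thm. 4.3]. We will find such a point on $Y$.

The quotient of $X$ by the multiplicative part of $X[p^c]$ has Serre--Tate coordinates $q_{ij}^{p^c}$, cf. [18, Sect. 4.1]. Hecke correspondences preserve special subvarieties. So we can assume that $q_{ij}\in 1+p^2O$ for all $i$ and $j$. For $\lambda\in O$, let $x_\lambda$ be the point whose Serre--Tate coordinates are $\exp(\lambda\log q_{ij})$. This defines an analytic disc. We have $x_1=x$ and $\ell(x_\lambda)=\lambda\ell(x)$, and $x_0$ is the canonical lift.

We consider the morphism from $P$ to the Grassmannian of $D_k$ which maps a frame to the inverse image of $\Fil^1$. Its image $Z$ is the compact dual of the $H(\mathbb R)^+$-orbit of Subsection 1.3. It is a smooth projective $k$-variety of dimension $d_H$ and it contains $\ell(x)$.

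We enlarge $K$ so that $Z$ is defined over $K$ and all $q_{ij}$'s belong to $K$. By (4) and (5) we have $(1\otimes\sigma_K)(\ell(x))=\gamma\ell(x)$. Thus $Z$ contains $\gamma^c\ell(x)$ for all $c\in\mathbb Z$. By property (ii), it contains the line $\mathbb C_p\ell(x)$.

Let $\mathcal U$ be a small polydisc around $x$ in the analytification of $Y'_{\mathbb C_p}$; we identify it with a neighborhood of $x$ in $Y$. Over $\mathcal U$, the basis of $D_k$ is a horizontal frame. It belongs to $P$ at $x$ and therefore at all points of $\mathcal U$. Thus $\ell$ maps $\mathcal U$ to $Z$.

By (4), $\ell$ is an injective immersion on the polydisc of $\mathcal S$ defined by $q_{ij}\in1+p^2O$. As $\dim(\mathcal U)=d_H=\dim(Z)$, the set $\ell(\mathcal U)$ is a neighborhood of $\ell(x)$ in $Z(\mathbb C_p)$. We conclude that $x_\lambda\in Y$ for all $\lambda$ close to $1$. By analytic continuation, the same holds for all $\lambda\in O$. So $Y$ contains the special point $x_0$, and therefore it is special.

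As $Y$ is the locus of $x$, it is the smallest special subvariety that contains $x$. It is defined over $\overline{\mathbb Q}$. Hence the transcendence degree of $x$ over $\mathbb Q$ is at most $\dim(Y)=\td_\Pi\Pi(x)$, and the three transcendence degrees are equal.\hfill$\square$

\subsection{Proof of Theorem \ref{T3} (c)}
We enlarge $K$ so that $x\in\mathcal S(O_K)$. Then $\ell(x)$ is defined over $K$, and so all $\log q_{ij}$'s belong to $\Pi\cap\breve K$. Let $M$ be their $K$-span. By (4) and (5), $M$ is stable under $\sigma_K$, and the eigenvalues of $\sigma_K$ on it are among the $\alpha_i\alpha_j$'s. None of them is a root of unity. On the other hand, each element of $(k+kt)\cap\breve K$ is annihilated by $(\sigma_K^c-1)^2$ for some $c\ge 1$. Thus $M\cap(k+kt)=0$.

Let $q_1,\ldots,q_n$ be multiplicatively independent Serre--Tate coordinates and let $z_i:=p^c\log q_i$, with $c$ large. The $z_i$'s are $\mathbb Q$-linearly independent elements of $M$, and therefore they are so modulo $k+kt$ as well. Here $H$ is trivial, and $x$, $\Omega$, and $z$ are defined over $\Pi$. By Theorem \ref{T1} (b), the numbers $\exp(z_i)=q_i^{p^c}$ are algebraically independent over $\Pi$.\hfill$\square$

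\subsection{Proof of Corollary \ref{C3}}
Let $X$ be the product of the $n$ elliptic curves. Its diagonal Serre--Tate coordinates are the given ones and the other ones are $1$. By Theorem \ref{T3} (b), the locus of the corresponding point of the product of $n$ modular curves is special.

A lift with complex multiplication of an ordinary elliptic curve has a root of unity as its Serre--Tate coordinate. Thus none of our curves has complex multiplication, and by hypothesis no two are isogenous. So the locus is a full connected component of the product, and $H=\text{SL}_2^n$. Theorem \ref{T1} (b) gives $\td_\Pi\Pi(x,\Omega)\ge 3n$.

For each factor we have $\omega=b+\log(q)a$ up to a factor in $\mathbb Q_p^\times$, where $(a,b)$ is the basis of (4); cf. [18, Sect. 4]. The cup product of $a$ and $b$ belongs to $\mathbb Q_p^\times$, and the one of $\omega$ and $u\,du/v+s\,\omega$ is $\pm1$. So $u\,du/v+s\,\omega\in\mathbb Q_p^\times a$. As $\log q\in k$, the coordinates of $a$ and $b$ in the basis $(du/v,u\,du/v)$ belong to $k(s)$.

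Hence $x$ and $\Omega$ are algebraic over the field generated over $\Pi$ by the $3n$ numbers $s$, $g_2$, and $g_3$. These numbers are therefore algebraically independent over $\Pi$.\hfill$\square$

\bigskip\noindent{\large\bf APPENDIX}
\appendix
\section{On the Ax--Schanuel theorem}
The next proposition is a form of the results of [2] and [9]. We include a proof because we need the derivations themselves and not only their number.

Let $F$ be a field extension of $k$, endowed with $k$-derivations $\partial_1,\ldots,\partial_e$ whose common kernel is $k$. Let $H$ be a connected, semisimple group over $k$ and let $\mathfrak h:=\text{Lie}(H)$. Let $P\to Y'$ be an $H$-torsor over a smooth, connected $k$-variety, endowed with an integrable connection whose leaves are Zariski dense. Let $\vartheta_P$ be the connection form. Let $\Omega\in P(F)$ lie above the generic point of $Y'$ and let $\vartheta:=\Omega^*(\vartheta_P)$. Let $z_1,\ldots,z_n\in F$ and $y_1,\ldots,y_n\in F^\times$. We consider the differential form
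$$\Theta:=\big(\vartheta,(dz_i-y_i^{-1}dy_i)_i\big)$$
of $F$ over $k$, with values in the Lie algebra $\mathfrak g:=\mathfrak h\oplus k^n$; here $k^n$ is abelian.

\begin{proposition}\label{PA}
We assume that $\Theta(\partial_j)=0$ for all $j$ and that the $z_i$'s are $\mathbb Q$-linearly independent modulo $k$. Then the map $\Theta:\Der_k(F)\to\mathfrak g\otimes_kF$ is onto.
\end{proposition}

\begin{proof}
We have $d\Theta=-\frac12[\Theta,\Theta]$. By Cartan's formula, the Lie derivative of $\Theta$ along each $\partial_j$ is $0$. So the kernel of the map $\mathfrak g^\vee\otimes_kF\to\Omega^1_{F/k}$ defined by $\Theta$ is stable under each $1\otimes\partial_j$. Its reduced echelon basis has therefore entries in $k$. Hence the image of $\Theta$ is of the form $\mathfrak a\otimes_kF$, where $\mathfrak a$ is a $k$-subspace of $\mathfrak g$.

If $\lambda\in\mathfrak g^\vee$ annihilates $\mathfrak a$, then $\lambda(\Theta)=0$ and thus also $\lambda([\Theta,\Theta])=0$. So $\mathfrak a$ is a Lie subalgebra of $\mathfrak g$.

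We check that $\mathfrak a$ surjects onto $k^n$. If not, then we have $\sum c_idy_i/y_i=d(\sum c_iz_i)$ for some non-zero $(c_i)\in k^n$. We take residues on a smooth projective model of the field $k(z_1,\ldots,z_n,y_1,\ldots,y_n)$. We get $\sum c_i\,\text{ord}_\Delta(y_i)=0$ for each prime divisor $\Delta$. This linear system has integral coefficients, and so it has a non-zero integral solution $(m_i)$. Then $\prod y_i^{m_i}\in k^\times$. Therefore $\sum m_iz_i$ is annihilated by all $\partial_j$'s and so it belongs to $k$. This is a contradiction.

We check that $\mathfrak a$ surjects onto $\mathfrak h$. A Lie subalgebra of $\mathfrak h$ and its algebraic hull have the same derived algebra, and we have $\mathfrak h=[\mathfrak h,\mathfrak h]$. So, if the image of $\mathfrak a$ is not $\mathfrak h$, then it is contained in the Lie algebra $\mathfrak h'$ of a connected subgroup $H'\subsetneq H$.

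Let $V\subset P$ be the Zariski closure of $\Omega$ and let $V'$ be the Zariski closure of $VH'$. On the tangent spaces at general points of $V$, and hence also of $V'$, the form $\vartheta_P$ takes values in $\mathfrak h'$. The space $\vartheta_P^{-1}(\mathfrak h')$ has dimension $\dim(Y')+\dim(H')$. As $V'$ dominates $Y'$ and is stable under $H'$, it has at least this dimension. So its general tangent space is equal to $\vartheta_P^{-1}(\mathfrak h')$, which contains the horizontal directions. Thus $V'$ contains an open subset of a leaf, and therefore $V'=P$. This contradicts the inequality $\dim(H')<\dim(H)$.

We conclude that $\mathfrak a$ contains $[\mathfrak a,\mathfrak a]=\mathfrak h$ and surjects onto $k^n$. Hence $\mathfrak a=\mathfrak g$.
\end{proof}

\end{document}
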